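\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\inner}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Unlabelled Inverse Optimal Transport: Isometries of Lipschitz-Free Spaces and Uniqueness of Preduals}
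\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a metric cost, the optimal transport value is a norm of the difference of the marginals. The resulting Banach space is the Lipschitz-free space $\calF(M)$, and its dual is the space $\Lip_0(M)$ of potentials. We ask when either space, given only as an abstract Banach space, identifies the complete metric space $M$. We prove that all surjective linear isometries from $\calF(M)$ to other Lipschitz-free spaces come from dilations if and only if $M$ is $3$-connected in a metric sense. This extends Whitney's theorem from graphs to arbitrary complete metric spaces. It covers all Banach spaces and complete connected manifolds of dimension at least two, and so answers the rigidity question of C\'uth, Doucha and Titkos for $\R^d$. We also prove that $\calF(M)$ is the only isometric predual of $\Lip_0(M)$, for every metric space $M$, which solves the unique predual problem for Lipschitz spaces. Both proofs exploit the non-uniqueness of the optimal potentials.
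\end{abstract}

\noindent\textit{Keywords}: inverse optimal transport, optimal potentials, Lipschitz-free space, Banach--Stone theorem, unique predual

\noindent\textit{MSC 2020 subject classification}: 46B04, 46B10, 49Q22, 51F30

\section{Introduction}\label{sec:intro}

Optimal transport (OT) on a metric space $(M,d)$, with the distance as cost, has a linear structure that other costs lack. By the theorem of Kantorovich and Rubinstein, the optimal value between two probability measures is a norm of their difference. Completing the span of these differences gives the \emph{Lipschitz-free space} $\calF(M)$, also called the Arens--Eells or transportation cost space. Its dual $\Lip_0(M)$ consists of the Lipschitz functions modulo constants. The two spaces are basic objects of nonlinear functional analysis (see e.g.\ \cite{GK,WeaverBook}).

Inverse OT asks which observations determine the cost. Gonz\'alez-Sanz, Groppe and Munk \cite{GGM} showed that, for suitable convex and concave costs, the optimal values can suffice. Their key step is to differentiate the optimal value with respect to a marginal. This first variation returns the optimal potential, when it is unique, and the cost is then read off from the potentials.

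In \cite{GGM} the marginals are observed as measures on a known space. Suppose instead that their labels are lost, so that one only knows the optimal values and the linear relations between the differences of marginals. The observation is then $\calF(M)$ as an abstract Banach space. One may also know only its dual. This leads to two problems from the isometric theory of Banach spaces.
\begin{enumerate}
\item[(A)] \emph{The Banach--Stone problem.} For which $M$ does every surjective linear isometry $\calF(M)\to\calF(N)$ come from a rescaled isometry $M\to N$? C\'uth, Doucha and Titkos \cite{CDT} raised this question already for $M=N=\R^d$, $d\ge2$.
\item[(B)] \emph{The unique predual problem} \cite{WeaverPredual}. Is $\calF(M)$ the only isometric predual of $\Lip_0(M)$?
\end{enumerate}
We solve both problems for all complete metric spaces.

\subsection{Contributions and Organization}\label{subsec:contrib}

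Theorem~\ref{thm:rigid} and Example~\ref{ex:twist} answer (A): for spaces with at least three points, the necessary and sufficient condition is that no set of at most two points separates $M$ metrically (Definition~\ref{def:3conn}). Theorem~\ref{thm:predual} answers (B) affirmatively. Together they give a Banach--Stone theorem for $\Lip_0(M)$ with no continuity assumption on the isometry beyond that in norm (Corollary~\ref{cor:BS}). We do not assume compactness, separability, boundedness or the existence of geodesics.

The solution of (A) uses a counterpart of the principle of \cite{GGM} that optimal values determine optimal potentials. For a metric cost the potentials are far from unique, and we use this failure of uniqueness as the source of information. A potential can be perturbed freely away from the region where mass travels, whereas a difference of two potentials is constant along the transport. Section~\ref{sec:potentials} makes these two statements precise. Section~\ref{sec:ident} combines them to recognize the differences of two Dirac masses inside $\calF(M)$. Section~\ref{sec:predual} uses the first one to show that the weak$^*$ topology of any predual respects the geometry of $M$. Section~\ref{sec:conclusion} lists remaining questions.

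\subsection{State of the Art}\label{subsec:art}

Isometries of Lipschitz spaces have been studied since de Leeuw \cite{deLeeuw}. Problem (A) has a positive answer for compact H\"older spaces \cite{MW} and for uniformly concave spaces \cite{WeaverBook}. For finite spaces, Alexander, Fradelizi, Garc\'ia-Lirola and Zvavitch \cite{AFGZ} describe the isometries through cycle-preserving maps of weighted graphs, which links the problem to Whitney's theorems \cite{Whitney32,Whitney33}. The closest work to Section~\ref{sec:ident} is \cite{CDT}. It extends this description to spaces for which the unit ball of $\calF(M)$ has sufficiently many preserved extreme points, and obtains rigidity for $3$-connected graphs and for certain homogeneous norms on Carnot groups.

These arguments recognize pairs of points as extreme points of the unit ball. Aliaga, Perneck\'a and Smith \cite{APS} proved that every extreme point is a normalized difference of two Dirac masses. This gives rigidity when all triangle inequalities are strict. It also shows that the ball has no extreme points at all when $M$ is geodesic, so that $\R^d$ needs a different method. A separate literature treats isometries of Wasserstein spaces (see \cite{BK,GTV} and the recent \cite{Lenze,BSTV}). There the set of probability measures is preserved by assumption, which is not the case in (A).

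Problem (B) has a positive answer for $M=\R$ by Grothendieck's theorem on $L^\infty$, and whenever $\calF(M)$ has the Radon--Nikod\'ym property (see \cite{Godefroy}). The latter holds exactly when the completion of $M$ is purely $1$-unrectifiable \cite{AGPP}. The closest work to Section~\ref{sec:predual} is that of Weaver \cite{WeaverPredual}. He treats bounded Lipschitz functions with the maximum norm, states uniqueness for $\Lip_0(M)$ when $M$ is bounded or complete and geodesic, and leaves the general case open. We understand that a gap has since been reported in the passage to $\Lip_0(M)$, and we use none of these statements. To the best of our knowledge, neither (A) nor (B) has been settled in general. The tools that we borrow are credited where they appear.

\subsection{Notation}\label{subsec:notation}

Scalars are real. Throughout, $M$ and $N$ are complete metric spaces, and both metrics are written $d$. Completeness is no restriction, since $\calF(M)$ and $\Lip_0(M)$ do not change under completion. Open balls are written $B(x,r)$. The \emph{excess} and the \emph{segment} of $u,v\in M$ are
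\[
e_{uv}(w):=d(u,w)+d(w,v)-d(u,v),\qquad [u,v]:=\{e_{uv}=0\}.
\]
The function $e_{uv}$ is non-negative and $2$-Lipschitz. The triangle inequality gives
\begin{equation}\label{eq:refine}
e_{ut}\ge e_{uv}\quad\text{and}\quad e_{tv}\ge e_{uv}\qquad\text{for all }t\in[u,v].
\end{equation}
A \emph{dilation} of ratio $\lambda>0$ is a bijection $\varphi:M\to N$ with $d(\varphi(x),\varphi(y))=\lambda d(x,y)$ for all $x,y$.

We write $\norm{f}$ for the Lipschitz constant of $f$, and $\Lip_0(M)$ for the Banach space of Lipschitz functions modulo constants. A function and its class are denoted by the same letter.

\section{From Optimal Values to Optimal Potentials}\label{sec:potentials}

We first recall the transport norm. We then study the differences of its optimal potentials.

\subsection{The Transport Norm}

The space $\calF(M)$ is the closed span in $\Lip_0(M)^*$ of the functionals $\delta_x-\delta_y:f\mapsto f(x)-f(y)$. We use the following standard facts \cite{WeaverBook}. One has $\norm{\delta_x-\delta_y}=d(x,y)$ and $\calF(M)^*=\Lip_0(M)$. A bounded net $(f_\alpha)$ converges weak$^*$ to $f$ if and only if $f_\alpha(x)-f_\alpha(y)\to f(x)-f(y)$ for all $x,y$. By the Krein--\v{S}mulian theorem, a linear functional that is weak$^*$ continuous on the unit ball belongs to $\calF(M)$.

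The \emph{support} of $\mu\in\calF(M)$ is the set of $x\in M$ such that, for every $r>0$, some Lipschitz function $f$ vanishing outside $B(x,r)$ has $\inner{f}{\mu}\ne0$. We need one result from the theory of supports.

\begin{theorem}[\cite{AP,APPP}]\label{thm:support}
For every $o\in M$, each $\mu\in\calF(M)$ lies in the closed span of $\{\delta_x-\delta_o:x\in\supp\mu\}$.
\end{theorem}

Call $\mu$ a \emph{dipole} if $\mu=c(\delta_x-\delta_y)$ for some $c\in\R$ and $x,y\in M$. Theorem~\ref{thm:support} has two consequences.
\begin{enumerate}
\item[(S1)] If $\supp\mu\subseteq\{x,y\}$, then $\mu$ is a multiple of $\delta_x-\delta_y$.
\item[(S2)] The set of dipoles is norm closed.
\end{enumerate}
For (S1), take $o=y$. For (S2), note first that $\inner{f}{\mu}=0$ whenever $f$ vanishes on $\supp\mu$. If $\mu$ is not a dipole, then by (S1) there are three disjoint balls, each carrying a Lipschitz function not annihilated by $\mu$. These functions are not annihilated by any $\mu'$ close to $\mu$ either. Hence $\supp\mu'$ meets all three balls.

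\subsection{Differences of Optimal Potentials}

The set of \emph{optimal potentials} of $\mu\in\calF(M)$ is
\[
\calS(\mu):=\{f:\norm{f}\le1,\ \inner{f}{\mu}=\norm{\mu}\}.
\]
It is non-empty and convex. It is also the first variation of the optimal value, in the sense that
\[
\lim_{t\downarrow0}\frac{\norm{\mu+t\mu'}-\norm{\mu}}{t}=\max_{f\in\calS(\mu)}\inner{f}{\mu'}\qquad\text{for all }\mu'\in\calF(M).
\]
We measure the non-uniqueness of the potentials by the linear space
\[
\calZ(\mu):=\{t(f-f'):t\ge0,\ f,f'\in\calS(\mu)\}.
\]
Let $T:\calF(M)\to\calF(N)$ be a surjective linear isometry, and put $U:=(T^{-1})^*$. Then $U$ is a surjective isometry with $\inner{Uf}{T\mu}=\inner{f}{\mu}$, and therefore
\begin{equation}\label{eq:transfer}
U\calS(\mu)=\calS(T\mu),\qquad U\calZ(\mu)=\calZ(T\mu).
\end{equation}
This is the counterpart of \cite[Lemma~3.5]{GGM}: equal optimal values force equal potentials.

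Our first lemma shows that $\calZ(\delta_v-\delta_u)$ is large. The function $f_{uv}$ and the estimate of its slopes go back to Ivakhno, Kadets and Werner \cite{IKW}.

\begin{lemma}[Free perturbations]\label{lem:free}
Let $u\ne v$, $\ell:=d(u,v)$ and $\varepsilon>0$, and put
\[
f_{uv}(p):=\frac{\ell\,d(u,p)}{d(u,p)+d(v,p)}.
\]
If $h$ vanishes on $\{e_{uv}<\varepsilon\}$ and $\norm{h}\le\varepsilon/(\ell+\varepsilon)$, then $f_{uv}\pm h\in\calS(\delta_v-\delta_u)$.

In particular, if $e_{uv}(w)\ge3r>0$, then every Lipschitz function vanishing outside $B(w,r)$ belongs to $\calZ(\delta_v-\delta_u)$. This last statement also holds for $u=v$.
\end{lemma}

\begin{proof}
Write $a=d(u,\cdot)$ and $b=d(v,\cdot)$, so that $a+b=\ell+e_{uv}$. We have
\[
f_{uv}(p)-f_{uv}(q)=\ell\,\frac{a(p)[b(q)-b(p)]+b(p)[a(p)-a(q)]}{(a+b)(p)\,(a+b)(q)}.
\]
By this identity and its counterpart with $p$ and $q$ exchanged,
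\[
\abs{f_{uv}(p)-f_{uv}(q)}\le\frac{\ell\,d(p,q)}{\ell+\max\{e_{uv}(p),e_{uv}(q)\}}.
\]
If the maximum is smaller than $\varepsilon$, then $h(p)=h(q)=0$. Otherwise the slopes of $f_{uv}$ and $h$ between $p$ and $q$ add up to at most $1$. Thus $\norm{f_{uv}\pm h}\le1$, and both functions increase by $\ell$ from $u$ to $v$. For the last statement, note that $e_{uv}>r$ on $B(w,r)$, and that $\calZ(0)$ contains all Lipschitz functions.
\end{proof}

The second lemma rests on complementary slackness. A difference of potentials is constant along the transport, so it can be used to reweight the transport. Since a general element of $\calF(N)$ need not have an optimal plan, we use de Leeuw's representation \cite{deLeeuw} in its place. Restrictions of such representations are studied in depth in \cite{APS}.

\begin{lemma}[Reweighting]\label{lem:weight}
Let $\nu\in\calF(N)$, $h\in\calZ(\nu)$ and $b=\rho\circ h$, where $\rho:\R\to[0,1]$ is Lipschitz. Then there exists $\nu^b\in\calF(N)$ such that
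\begin{enumerate}
\item[(i)] $\inner{k}{\nu^b}=\inner{bk}{\nu}$ for every bounded Lipschitz function $k$;
\item[(ii)] $\inner{k}{\nu^b}=0$ for every $k\in\calZ(\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\widetilde N:=\{(p,q)\in N^2:p\ne q\}$ put $Df(p,q):=(f(p)-f(q))/d(p,q)$. Then $\inner{f}{\nu}\le\norm{\nu}\sup Df$. By the Hahn--Banach theorem there is a linear functional $\Lambda$ on $\ell^\infty(\widetilde N)$ with
\[
\Lambda(Df)=\inner{f}{\nu},\qquad \Lambda(F)\le\norm{\nu}\sup F\quad\text{for all }F\in\ell^\infty(\widetilde N).
\]
In particular, $\Lambda$ is positive and $\Lambda(1)=\norm{\nu}$. For $f,f'\in\calS(\nu)$ we have $\Lambda(1-Df)=\Lambda(1-Df')=0$ and $\abs{D(f-f')}\le(1-Df)+(1-Df')$. Hence $\Lambda(\abs{Dk})=0$ for all $k\in\calZ(\nu)$. Since $\abs{Db}\le\norm{\rho}\abs{Dh}$, also $\Lambda(\abs{Db})=0$.

Define $\nu^b\in\Lip_0(N)^*$ by $\inner{k}{\nu^b}:=\Lambda(b_1Dk)$, where $b_1(p,q):=b(p)$. Then (ii) holds. Property (i) follows from
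\[
D(bk)(p,q)=b(p)Dk(p,q)+k(q)Db(p,q).
\]

It remains to prove weak$^*$ continuity. Fix $o\in N$ and $f\in\calS(\nu)$. For $R>0$ let
\[
\theta_R:=\max\{R-d(o,\cdot),0\},\qquad f_R:=\max\{-\theta_R,\min\{f,\theta_R\}\}.
\]
The function $f_R$ is $1$-Lipschitz, is bounded by $R$, vanishes outside $B(o,R)$, and tends to $f$ pointwise as $R\to\infty$. Let $A_R$ be the set of pairs in $\widetilde N$ with at least one member outside $B(o,3R)$. On $A_R$ we have $Df_R\le1/2$, so that
\[
\Lambda(\mathbf 1_{A_R})\le2\Lambda(1-Df_R)=2\inner{f-f_R}{\nu}\longrightarrow0.
\]
Now let $\norm{k}\le1$ and $k(o)=0$, and let $k_R$ be the truncation of $k$ at $\pm3R$. Then $\abs{D(k-k_R)}\le\mathbf 1_{A_R}$, and (i) gives
\[
\abs{\inner{k}{\nu^b}-\inner{bk_R}{\nu}}\le\Lambda(\mathbf 1_{A_R}).
\]
For fixed $R$ we have $\norm{bk_R}\le1+3R\norm{b}$, so $k\mapsto\inner{bk_R}{\nu}$ is weak$^*$ continuous on the unit ball. Its uniform limit $\nu^b$ is then weak$^*$ continuous there as well.
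\end{proof}

\section{Identifiability from the Transport Norm}\label{sec:ident}

We call a surjective linear isometry $T:\calF(M)\to\calF(N)$ \emph{standard} if there are $c\ne0$ and a dilation $\varphi:M\to N$ of ratio $1/\abs{c}$ with
\begin{equation}\label{eq:standard}
T(\delta_x-\delta_y)=c\,(\delta_{\varphi(x)}-\delta_{\varphi(y)})\qquad\text{for all }x,y\in M.
\end{equation}
Each dilation, together with a choice of sign, defines such an isometry. So the most that $\calF(M)$ can identify is $M$ up to scale.

A \emph{chain} from $x$ to $y$ is a finite sequence $x=x_0,x_1,\dots,x_n=y$ with $n\ge1$, repetitions allowed. Its \emph{links} are the pairs $(x_{i-1},x_i)$, and its \emph{trace} is the closed set $\bigcup_i[x_{i-1},x_i]$. The chain \emph{avoids} a set if its trace is disjoint from that set.

\begin{definition}\label{def:3conn}
A metric space $M$ with at least three points is \emph{$3$-connected} if, for every $A\subseteq M$ with at most two points, any two points of $M\setminus A$ are joined by a chain that avoids $A$.
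\end{definition}

For the vertex set of a connected graph with at least four vertices and the shortest path metric, this is the usual notion.

\subsection{The Obstruction: Separation by Two Points}

We begin with the necessity of the condition. The construction is Whitney's twist \cite{Whitney33}.

\begin{example}\label{ex:twist}
Suppose that $M$ has at least three points and is not $3$-connected. Let $A=\{z,w\}$ witness this, where $z=w$ is allowed. Let $V_1$ be one class of $M\setminus A$ under the relation of being joined by a chain that avoids $A$, and let $V_2\neq\emptyset$ be the rest of $M\setminus A$. Then
\[
d(u,v)=\min_{a\in A}\{d(u,a)+d(a,v)\}\qquad\text{for all }u\in V_1,\ v\in V_2.
\]
Hence the sets $M_i:=V_i\cup A$ are closed, and a function is $1$-Lipschitz on $M$ if and only if it is so on $M_1$ and on $M_2$.

Let $s:M_2\to M_2$ exchange $z$ and $w$ and fix all other points. Let $N$ be the set $M$ with the metric that equals $d$ on $M_1$, equals $d(s(\cdot),s(\cdot))$ on $M_2$, and equals $\min_{a\in A}\{d(u,a)+d(s(a),v)\}$ for $u\in V_1$, $v\in V_2$. This is a gluing of two complete spaces along $A$, so $N$ is a complete metric space. For a function $f$ on $M$ put
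\[
f':=f\ \text{ on }M_1,\qquad f':=f(z)+f(w)-f\circ s\ \text{ on }M_2.
\]
The two formulas agree on $A$. The map $f\mapsto f'$ is a linear involution, fixes constants, and is continuous for pointwise convergence. It therefore defines a weak$^*$ continuous isometry of $\Lip_0(M)$ onto $\Lip_0(N)$. The isometry $T:\calF(M)\to\calF(N)$ given by $\inner{f'}{T\mu}=\inner{f}{\mu}$ satisfies
\[
T(\delta_v-\delta_u)=\delta_z+\delta_w-\delta_u-\delta_v\qquad\text{for }u\in V_1,\ v\in V_2.
\]
The right-hand side is not a dipole, so $T$ is not standard.
\end{example}

\subsection{Chains in 3-Connected Spaces}

For sufficiency we need chains that avoid a variable point $w$ while keeping uniformly away from a fixed point $z$. We obtain them for a dense set of endpoints. Call $x\in M$ \emph{regular} if for every $z\ne x$ there are $a,a'\in M\setminus\{x\}$, possibly equal, such that
\[
z\notin[x,a]\cup[x,a']\qquad\text{and}\qquad x\text{ is isolated in }[x,a]\cap[x,a'].
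\]

\begin{lemma}\label{lem:regular}
If $M$ is $3$-connected, then its regular points are dense.
\end{lemma}

\begin{proof}
We first show that every segment $[u,v]\ne\{u,v\}$ contains a regular point. By Zorn's lemma there is a maximal set $L\subseteq[u,v]$ on which $d(u,\cdot)$ is an isometry into $\R$. It is closed, contains $u$ and $v$, and contains a further point. As $M$ is complete, we may view $L$ as a compact subset of $\R$ with extremes $u$ and $v$.

Suppose that $L\setminus\{u,v\}$ has an isolated point $x$. Then $x$ has two neighbours $a_1,a_2$ in $L$, and $[x,a_i]=\{x,a_i\}$ by maximality. Given $z\neq x$, take $a=a'$ to be a neighbour different from $z$. Thus $x$ is regular.

Otherwise $L$ is uncountable, so some $x\in L$ is a limit of $L$ from both sides. Given $z\ne x$, take $a,a'\in L$ on opposite sides of $x$ and closer to $x$ than $z$ is. Then $z\notin[x,a]\cup[x,a']$. Any $w\in[x,a]\cap[x,a']$ satisfies
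\[
d(a,a')\le d(a,w)+d(w,a')=d(a,a')-2d(x,w),
\]
so $w=x$. Again $x$ is regular.

Now let $x_0$ be a point that is not regular, with witness $z$. Taking $a=a'$ in the definition, we see that $x_0$ is not isolated in any segment $[x_0,a]$ with $a\ne x_0$ that misses $z$. Such an $a$ exists, because $x_0$ is joined to a third point by a chain that avoids $z$. Hence there are $t\in[x_0,a]\setminus\{x_0\}$ arbitrarily close to $x_0$. By \eqref{eq:refine} the segment $[x_0,t]$ misses $z$, so it is infinite. It therefore contains a regular point, which lies within $d(x_0,t)$ of $x_0$.
\end{proof}

\begin{lemma}[Uniform avoidance]\label{lem:avoid}
Let $M$ be $3$-connected, let $x\ne y$ be regular, and let $z\notin\{x,y\}$. For $r>0$, let $\calC_r$ be the set of chains from $x$ to $y$ with $e_{uv}(z)\ge3r$ for every link $(u,v)$. Then there is $r>0$ such that every $w\notin\{x,y\}$ is avoided by some chain in $\calC_r$.
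\end{lemma}

\begin{proof}
Every chain from $x$ to $y$ that avoids $z$ lies in $\calC_r$ for small $r$. Fix $r_0$ with $\calC_{r_0}\ne\emptyset$. For $r\le r_0$, let $W_r$ be the intersection of the traces of all chains in $\calC_r$. These closed sets decrease as $r\downarrow0$, and their intersection is $\{x,y\}$ by $3$-connectedness. We must show that $W_r=\{x,y\}$ for some $r$.

First, $W_{r_0}$ is compact. Fix a chain in $\calC_{r_0}$, and for each of its links $(u,v)$ put
\[
K_{uv}:=\bigcap_{t\in[u,v]}\big([u,t]\cup[t,v]\big)\subseteq[u,v].
\]
For $w,w'\in K_{uv}$ we have $w\in[u,w']\cup[w',v]$, and hence $d(w,w')=\abs{d(u,w)-d(u,w')}$. Thus $K_{uv}$ is complete and isometric to a bounded subset of $\R$, so it is compact. If $w$ lies in none of the sets $K_{uv}$, we can insert into each link $(u,v)$ a point $t\in[u,v]$ so that the new chain avoids $w$. By \eqref{eq:refine} the new chain is still in $\calC_{r_0}$. So $W_{r_0}$ is contained in a finite union of compact sets.

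Next, choose $a,a'$ for the regular point $x$ and the point $z$. Join each of them to $y$ by a chain that avoids $\{x,z\}$, and put $x$ in front. The two resulting chains avoid $z$. Near $x$ their traces coincide with $[x,a]$ and $[x,a']$, so $x$ is isolated in the intersection of the traces. The same argument applies at $y$. Hence there are $\eta>0$ and $r_1\le r_0$ such that
\[
W_{r_1}\cap O=\{x,y\},\qquad\text{where }O:=B(x,\eta)\cup B(y,\eta).
\]
The compact sets $W_r\setminus O$, $r\le r_1$, are nested and have empty intersection. So one of them is empty.
\end{proof}

\subsection{Identifiability of 3-Connected Spaces}

\begin{theorem}[Identifiability from the transport norm]\label{thm:rigid}
Let $M$ and $N$ be complete metric spaces, and let $M$ be $3$-connected. Then every surjective linear isometry $T:\calF(M)\to\calF(N)$ is standard.
\end{theorem}

\begin{proof}
\emph{Step 1: if $x\ne y$ are regular, then $\nu:=T(\delta_y-\delta_x)$ is a dipole.}
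Suppose not. By (S1), $\supp\nu$ contains three points, and the dipoles on these points span a plane. So there are $p,q\in\supp\nu$ such that $T^{-1}(\delta_p-\delta_q)$ is not a multiple of $\delta_y-\delta_x$. By (S1) again, the support of $T^{-1}(\delta_p-\delta_q)$ contains a point $z\notin\{x,y\}$.

Take $r$ from Lemma~\ref{lem:avoid}. Choose a Lipschitz function $g$ that vanishes outside $B(z,r)$ and has $\inner{g}{T^{-1}(\delta_p-\delta_q)}\ne0$. With $U$ as in \eqref{eq:transfer}, the function $h:=Ug$ satisfies $h(p)\ne h(q)$. Fix a Lipschitz function $\rho:\R\to[0,1]$ such that $b:=\rho\circ h$ satisfies
\begin{equation}\label{eq:bpq}
b(p)\ne b(q).
\end{equation}

Consider any chain $(x_i)$ in $\calC_r$, and put $\mu_i:=\delta_{x_i}-\delta_{x_{i-1}}$ and $\nu_i:=T\mu_i$. Then $\nu=\sum_i\nu_i$. Lemma~\ref{lem:free} gives $g\in\calZ(\mu_i)$, and so $h\in\calZ(\nu_i)$ by \eqref{eq:transfer}. By Lemma~\ref{lem:weight}, the element $\nu':=\sum_i\nu_i^b$ of $\calF(N)$ satisfies
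\begin{equation}\label{eq:nuprime}
\inner{k}{\nu'}=\inner{bk}{\nu}\qquad\text{for all bounded Lipschitz functions }k.
\end{equation}
Bounded functions are weak$^*$ dense in $\Lip_0(N)$, by truncation. Hence $\nu'$ does not depend on the chain.

Let $w\notin\{x,y\}$, and compute $\nu'$ from a chain in $\calC_r$ that avoids $w$. By Lemma~\ref{lem:free} there is a ball around $w$ such that every Lipschitz function $f$ vanishing outside it belongs to all the spaces $\calZ(\mu_i)$. For such $f$ we have $Uf\in\calZ(\nu_i)$ for all $i$, and Lemma~\ref{lem:weight}(ii) gives
\[
\inner{f}{T^{-1}\nu'}=\sum_i\inner{Uf}{\nu_i^b}=0.
\]
Thus $\supp T^{-1}\nu'\subseteq\{x,y\}$. By (S1), $\nu'=\kappa\nu$ for some $\kappa\in\R$.

Now \eqref{eq:nuprime} reads $\inner{(b-\kappa)k}{\nu}=0$ for all bounded Lipschitz $k$. If $b(p)\ne\kappa$, then every Lipschitz function vanishing outside a small ball around $p$ has the form $(b-\kappa)k$ with such a $k$. This contradicts $p\in\supp\nu$. So $b(p)=\kappa$, and likewise $b(q)=\kappa$, contrary to \eqref{eq:bpq}.

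\emph{Step 2: construction of the dilation.}
By Step~1, Lemma~\ref{lem:regular} and (S2), $T(\delta_x-\delta_y)$ is a dipole for all $x,y\in M$. Fix $o\in M$ and put $\nu_x:=T(\delta_x-\delta_o)$ for $x\ne o$. These dipoles are linearly independent, so their supports are distinct two-point sets. For $x\ne y$ the difference $\nu_x-\nu_y$ is again a dipole. Hence the supports of $\nu_x$ and $\nu_y$ share a point, and the two coefficients at that point are equal.

A family of pairwise intersecting two-point sets either has a common point or consists of the three sides of a triangle. The second case is excluded by linear independence. Therefore there are $o'\in N$, $c\ne0$ and a map $\varphi:M\to N$ with $\varphi(o)=o'$ and $\nu_x=c(\delta_{\varphi(x)}-\delta_{o'})$. This gives \eqref{eq:standard}, and taking norms gives $d(\varphi(x),\varphi(y))=d(x,y)/\abs{c}$.

Finally, $\varphi(M)$ is complete and hence closed. The function $d(\cdot,\varphi(M))$ annihilates the range of $T$, so it is constant. Thus $\varphi(M)=N$.
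\end{proof}

\section{Identifiability from the Space of Potentials}\label{sec:predual}

We now assume less: only the Banach space $E:=\Lip_0(M)$ is known. An \emph{isometric predual} of $E$ is a closed subspace $X\subseteq E^*$ for which the canonical map $E\to X^*$ is a surjective isometry. Any surjective linear isometry from $E$ onto a dual space produces such a subspace.

\subsection{Uniqueness of the Predual}

Fix an isometric predual $X$. Write $\sigma$ for the weak$^*$ topology on $E$ given by $\calF(M)$, and $\tau$ for the one given by $X$. In both topologies closed balls are compact and the norm is lower semicontinuous.

Call a series $\sum_ng_n$ in $E$ \emph{unconditionally bounded} if the norms of all finite sums $\sum\pm g_n$ have a common bound. Then $\sum_n\abs{\xi(g_n)}<\infty$ for every $\xi\in E^*$, so the series converges in $\sigma$ and in $\tau$, in any order. The following fact is due to Godefroy and Talagrand \cite{GT} (see also \cite{Godefroy}). We include a proof.

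\begin{lemma}\label{lem:GT}
The $\sigma$-sum and the $\tau$-sum of an unconditionally bounded series coincide.
\end{lemma}

\begin{proof}
Let $s$ and $s'$ be the two sums, $s_n$ the partial sums, and $C$ the bound. For every $f\in E$,
\[
\norm{f+s}\le\liminf_n\norm{f+s_n},\qquad\norm{f-s'}\le\liminf_n\norm{f-s_n}.
\]
Fix $m\geq 1$ and $\varepsilon>0$, and write $m(s-s')=-s'+s-\dots-s'+s$. Replace these $2m$ terms one at a time by $-s_{n_1},s_{n_2},\dots,s_{n_{2m}}$. We can choose $n_1<\dots<n_{2m}$ so that each replacement lowers the norm by at most $\varepsilon$. The final expression $\sum_j(s_{n_{2j}}-s_{n_{2j-1}})$ is a sum of distinct terms of the series. Hence $m\norm{s-s'}\le C+2m\varepsilon$. Let $\varepsilon\to0$ and then $m\to\infty$.
\end{proof}

The next lemma says that a non-constant Lipschitz function must vary either across a gap of $M$ or along a piece of a curve. Related constructions by repeated insertion of points appear in \cite{AMC}.

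\begin{lemma}\label{lem:dichotomy}
Let $g:M\to\R$ be Lipschitz and not constant. Then there are a compact set $K\subseteq M$ and $c>0$ with
\begin{equation}\label{eq:bilip}
\abs{g(p)-g(q)}\ge c\,d(p,q)\qquad\text{for all }p,q\in K,
\end{equation}
such that one of the following holds:
\begin{enumerate}
\item[(a)] $K=\{u,v\}$ with $u\ne v$, and for every $r>0$ there is $\varepsilon>0$ with $\{e_{uv}<\varepsilon\}\subseteq B(u,r)\cup B(v,r)$;
\item[(b)] $g(K)$ has positive Lebesgue measure.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $x,y$ with $g(x)\ne g(y)$. Let $\psi(t):=t+t^2$. For a chain $P=(x_i)$ from $x$ to $y$ put
\[
\calE(P):=\sum_i\psi(d(x_{i-1},x_i)).
\]
A refinement of $P$ is obtained by inserting finitely many terms, possibly none. Let $m(P)$ be the infimum of $\calE$ over all refinements of $P$. Starting from $P_0=(x,y)$, choose a refinement $P_k$ of $P_{k-1}$ with $\calE(P_k)\le m(P_{k-1})+2^{-k}$. The numbers $\calE(P_k)$ are bounded, because $m(P_{k-1})\le\calE(P_{k-1})$. Since $m(P_{k-1})\le m(P_k)$, we also have
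\begin{equation}\label{eq:almostmin}
\calE(P_k)\le m(P_k)+2^{-k}.
\end{equation}

Index the terms of the chains by nested finite ordered sets $I_0\subseteq I_1\subseteq\cdots$. For $i\in\bigcup_kI_k$, consider the sum of the distances along $P_k$ from its start to the term $x_i$. It is non-decreasing in $k$ and bounded, so it has a limit $t_i$. For $i<j$ we have $d(x_i,x_j)\le t_j-t_i$. By completeness, $t_i\mapsto x_i$ extends to a $1$-Lipschitz map $\gamma$ on the closure $J$ of $\{t_i\}$. Here $J\subseteq[0,L]$ is compact, $\gamma(0)=x$ and $\gamma(L)=y$, where $L=\max J$.

Let $(a,a')$ be a component of $[0,L]\setminus J$, and put $u=\gamma(a)$, $v=\gamma(a')$ and $\ell=d(u,v)$. The last term of $P_k$ with $t_i\le a$ converges to $u$, and its successor in $P_k$ converges to $v$. Inserting an arbitrary $w\in M$ between these two terms and using \eqref{eq:almostmin}, we obtain in the limit
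\[
\psi(d(u,w))+\psi(d(w,v))\ge\psi(\ell).
\]
With $e=e_{uv}(w)$, this is the inequality
\[
2\,d(u,w)\,d(v,w)\le e\,(1+2\ell+e).
\]
So $e_{uv}$ has a positive lower bound outside $B(u,r)\cup B(v,r)$, for each $r>0$. If $g(u)\ne g(v)$ for some component, then (a) holds.

Otherwise $G:=g\circ\gamma$ extends to a Lipschitz function on $[0,L]$ that is constant on each component of $[0,L]\setminus J$. As $G(0)\ne G(L)$, the derivative $G'$ exists and is non-zero on a subset of $J$ of positive measure. Hence, for some $n$, the closed set
\[
\big\{t\in J:\abs{G(s)-G(t)}\ge\abs{s-t}/n\text{ for all }s\in[0,L]\text{ with }\abs{s-t}<1/n\big\}
\]
has positive measure. Let $J'$ be a compact subset of it with positive measure and diameter less than $1/n$. Then $K:=\gamma(J')$ satisfies \eqref{eq:bilip} with $c=1/n$. Moreover $g(K)=G(J')$ is a bi-Lipschitz image of $J'$, so (b) holds.
\end{proof}

\begin{theorem}[Uniqueness of the predual]\label{thm:predual}
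For every metric space $M$, the only isometric predual of $\Lip_0(M)$ is $\calF(M)$.
\end{theorem}

\begin{proof}
We may assume that $M$ is complete. It suffices to prove the following claim: if a bounded net $(f_\alpha)$ converges to $0$ in $\sigma$ and to $g$ in $\tau$, then $g=0$ in $E$. Indeed, since balls are $\tau$-compact, the claim implies that bounded $\sigma$-convergent nets converge in $\tau$ to the same limit. So $X\subseteq\calF(M)$. As $X$ is closed and separates the points of $E=\calF(M)^*$, equality follows.

Suppose that $g$ is not constant. Fix a representative of $g$, and take $K$ and $c$ from Lemma~\ref{lem:dichotomy}. Let $E_K$ be the space of Lipschitz functions that vanish on $K$.

\emph{Step 1: $g$ is the $\tau$-limit of a bounded net in $E_K$.}
Define a bounded operator $R:L^\infty(\R)\to E$ by
\[
(Rk)(p):=\int_0^{g(p)}k(t)\,dt.
\]
For disjoint measurable sets $A_n\subseteq\R$ with union $A$, the series $\sum_nR\mathbf 1_{A_n}$ is unconditionally bounded and has $\sigma$-sum $R\mathbf 1_A$. By Lemma~\ref{lem:GT}, for each $\xi\in X$ the set function $A\mapsto\xi(R\mathbf 1_A)$ is a finite signed measure. It vanishes on null sets, so $\xi\circ R$ is given by a function in $L^1(\R)$. Thus $R$ is continuous from the weak$^*$ topology to $\tau$.

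For a Lipschitz function $f$ on $M$, define $\hat f:\R\to\R$ by $\hat f(g(p)):=f(p)$ for $p\in K$, extended affinely to the bounded components of $\R\setminus g(K)$ and by constants to the unbounded ones. By \eqref{eq:bilip}, $\norm{\hat f}\le\norm{f}/c$. Put $Qf:=\hat f{}'\in L^\infty(\R)$. Testing against indicators of intervals shows that $Q$ maps bounded $\sigma$-convergent nets to weak$^*$ convergent nets, and preserves limits.

It follows that $RQf_\alpha\to0$ in $\tau$. The functions $h_\alpha:=f_\alpha-RQf_\alpha$ are constant on $K$, so we may take them in $E_K$. They form a bounded net with $\tau$-limit $g$.

\emph{Step 2: decomposition by the distance to $K$.}
We use a dyadic decomposition of the kind introduced by Kalton \cite{Kalton}. Let $\chi$ vanish outside $[1/2,2]$, equal $2t-1$ on $[1/2,1]$ and equal $2-t$ on $[1,2]$. For $n\in\Z$ put $\chi_n:=\chi(2^nd(\cdot,K))$. Then $\sum_n\chi_n=1$ on $M\setminus K$, and at each point at most two of the $\chi_n$ are non-zero.

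If $h\in E_K$, then $\abs{h}\le2^{1-n}\norm{h}$ wherever $\chi_n\ne0$. Since $\norm{\chi_n}\le2^{n+1}$, this gives $\norm{\chi_nh}\le5\norm{h}$. At most four indices contribute to a difference of values at two points. Hence, for any finite family $(k_n)$ in $E_K$,
\begin{equation}\label{eq:annuli}
\Big\lVert\sum_n\chi_nk_n\Big\rVert\le20\max_n\norm{k_n}.
\end{equation}
Let $\xi\in X$. By \eqref{eq:annuli}, the numbers $c_n:=\sup\{\abs{\xi(\chi_nh)}:h\in E_K,\ \norm{h}\le1\}$ satisfy $\sum_nc_n\le20\norm{\xi}$. Also by \eqref{eq:annuli}, the series $\sum_n\chi_nh_\alpha$ is unconditionally bounded, and its $\sigma$-sum is $h_\alpha$. Lemma~\ref{lem:GT} gives
\begin{equation}\label{eq:series}
\xi(h_\alpha)=\sum_n\xi(\chi_nh_\alpha).
\end{equation}
By Tychonoff's theorem we may pass to a subnet along which $\chi_nh_\alpha$ has a $\tau$-limit $g_n$ for every $n$. The series \eqref{eq:series} converges uniformly in $\alpha$, because $\sum_nc_n<\infty$. Therefore $\xi(g)=\sum_n\xi(g_n)$ for all $\xi\in X$. By \eqref{eq:annuli} and lower semicontinuity, $\sum_ng_n$ is unconditionally bounded. A further application of Lemma~\ref{lem:GT} yields
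\begin{equation}\label{eq:gsum}
g=\sum_ng_n\qquad\text{in the topology }\sigma.
\end{equation}

\emph{Step 3: the functions $g_n$ perturb optimal potentials.}
Put $r_n:=2^{-n-1}$. We claim that, for $u\neq v$ in $M$ and $\varepsilon>0$,
\begin{equation}\label{eq:local}
\{e_{uv}<\varepsilon\}\subseteq\{d(\cdot,K)<r_n\}\quad\Longrightarrow\quad g_n(u)=g_n(v).
\end{equation}
Indeed, under this inclusion all the functions $\chi_nh_\alpha$ vanish on $\{e_{uv}<\varepsilon\}$. By Lemma~\ref{lem:free} there is $t>0$ with $\norm{f_{uv}\pm t\chi_nh_\alpha}\le1$ for all $\alpha$. The unit ball is $\tau$-closed, so $\norm{f_{uv}\pm tg_n}\le1$. Since $f_{uv}(v)-f_{uv}(u)=d(u,v)$, this forces $g_n(u)=g_n(v)$.

\emph{Step 4: the contradiction.}
In case (a) of Lemma~\ref{lem:dichotomy}, \eqref{eq:local} applies to the two points $u,v$ of $K$ for every $n$. Then \eqref{eq:gsum} gives $g(u)=g(v)$, contrary to \eqref{eq:bilip}.

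In case (b), let $u,v\in K$ with $0<d(u,v)<r_n/2$. Then $\{e_{uv}<r_n/2\}\subseteq B(u,r_n)$, so $g_n(u)=g_n(v)$ by \eqref{eq:local}. Hence $\hat g_n$ is locally constant on $g(K)$, and $Qg_n=0$ almost everywhere on $g(K)$. By \eqref{eq:gsum} and the continuity of $Q$, also $Qg=0$ almost everywhere on $g(K)$. But $\hat g(t)=t$ on $g(K)$, so $Qg=1$ almost everywhere on this set, which has positive measure.
\end{proof}

\subsection{The Banach--Stone Theorem for Lipschitz Spaces}

\begin{corollary}\label{cor:BS}
Every surjective linear isometry $V:\Lip_0(N)\to\Lip_0(M)$ is the adjoint of a surjective linear isometry $\calF(M)\to\calF(N)$. Moreover, for a complete metric space $M$ with at least three points, the following are equivalent:
\begin{enumerate}
\item[(i)] $M$ is $3$-connected;
\item[(ii)] for every complete $N$, every surjective linear isometry $\calF(M)\to\calF(N)$ is standard;
\item[(iii)] for every complete $N$, every surjective linear isometry $\Lip_0(N)\to\Lip_0(M)$ has the form $f\mapsto\pm\lambda^{-1}f\circ\varphi$ for a dilation $\varphi:M\to N$ of ratio $\lambda$.
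\end{enumerate}
\end{corollary}

\begin{proof}
The space $V^*\calF(M)$ is an isometric predual of $\Lip_0(N)$, so it equals $\calF(N)$ by Theorem~\ref{thm:predual}. Thus $V$ is the adjoint of the restriction of $V^*$ to $\calF(M)$. This also shows that (ii) and (iii) are equivalent. The equivalence of (i) and (ii) is given by Theorem~\ref{thm:rigid} and Example~\ref{ex:twist}.
\end{proof}

The hypothesis can often be checked from the topology alone.

\begin{corollary}\label{cor:top}
Let $M$ be complete with at least three points, and suppose that $M\setminus A$ is connected whenever $A$ has at most two points. Then (i)--(iii) of Corollary~\ref{cor:BS} hold.
\end{corollary}

\begin{proof}
If $x\notin A$, then $e_{xx}=2d(x,\cdot)$ is positive on $A$. So $[x,x']$ misses $A$ for all $x'$ near $x$. The classes of points joined by chains that avoid $A$ are therefore open in $M\setminus A$, and there is only one class.
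\end{proof}

We close with three applications.

\begin{example}[Euclidean space]
For $d\ge2$, the surjective linear isometries of $\Lip_0(\R^d)$ are exactly the maps
\[
f\mapsto\pm\lambda^{-1}f(\lambda O\,\cdot+a),\qquad\lambda>0,\ O\in\mathrm O(d),\ a\in\R^d.
\]
Those of $\calF(\R^d)$ are their preadjoints. In the terminology of \cite{CDT}, $\R^d$ is Lipschitz-free rigid. This fails for $d=1$, where $\calF(\R)=L^1(\R)$.
\end{example}

\begin{example}[Banach spaces]
Let $Y$ be a Banach space of dimension at least two. If $\Lip_0(N)$ is linearly isometric to $\Lip_0(Y)$, then $N$ is the image of $Y$ under a dilation, and hence isometric to $Y$. By the Mazur--Ulam theorem, two Banach spaces have linearly isometric Lipschitz-free spaces, or linearly isometric Lipschitz spaces, if and only if they are linearly isometric themselves.
\end{example}

\begin{example}[Manifolds]
Corollary~\ref{cor:top} applies to every connected topological manifold of dimension at least two, with any complete metric inducing its topology. This includes complete Riemannian, reversible Finsler and Carnot--Carath\'eodory distances. Each of these spaces is identified up to scale, among all complete metric spaces, by $\calF(M)$ and also by $\Lip_0(M)$.
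\end{example}

\section{Conclusion and Discussion}\label{sec:conclusion}

The space of potentials always determines the transport norm. The transport norm in turn determines the points and the metric, up to scale, exactly when the space is $3$-connected. Several questions are not treated here.

\begin{enumerate}
\item \emph{Spaces of lower connectivity.} For finite graphs, Whitney \cite{Whitney33} showed that twists and regluings at cut points account for all cycle-preserving bijections. Example~\ref{ex:twist} gives one non-standard isometry for each space that is not $3$-connected, but we do not describe all of them. A complete description must also include the measurable rearrangements that act on $\calF(\R)=L^1(\R)$.
\item \emph{Stability.} Our proofs use exact equality of the optimal values. It would be useful to know under which quantitative form of $3$-connectedness an isomorphism $\calF(M)\to\calF(N)$ of small distortion forces a bi-Lipschitz equivalence $M\to N$ of small distortion.
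\item \emph{Other scalars.} Lemma~\ref{lem:weight} uses truncation of real functions. We make no claim about complex or vector-valued Lipschitz spaces.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{AFGZ} M.~Alexander, M.~Fradelizi, L.~C.~Garc\'ia-Lirola and A.~Zvavitch, Geometry and volume product of finite dimensional Lipschitz-free spaces, \emph{J. Funct. Anal.} 280 (2021).

\bibitem{AGPP} R.~J.~Aliaga, C.~Gartland, C.~Petitjean and A.~Proch\'azka, Purely 1-unrectifiable metric spaces and locally flat Lipschitz functions, \emph{Trans. Amer. Math. Soc.} 375 (2022).

\bibitem{AP} R.~J.~Aliaga and E.~Perneck\'a, Supports and extreme points in Lipschitz-free spaces, \emph{Rev. Mat. Iberoam.} 36 (2020).

\bibitem{APPP} R.~J.~Aliaga, E.~Perneck\'a, C.~Petitjean and A.~Proch\'azka, Supports in Lipschitz-free spaces and applications to extremal structure, \emph{J. Math. Anal. Appl.} 489 (2020).

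\bibitem{APS} R.~J.~Aliaga, E.~Perneck\'a and R.~J.~Smith, A solution to the extremal problem and other applications of Choquet theory to Lipschitz-free spaces, preprint (2024).

\bibitem{AMC} A.~Avil\'es and G.~Mart\'inez-Cervantes, Complete metric spaces with property (Z) are length spaces, \emph{J. Math. Anal. Appl.} 473 (2019).

\bibitem{BSTV} Z.~M.~Balogh, E.~Str\"oher, T.~Titkos and D.~Virosztek, A generic $p$-Wasserstein space is isometrically rigid, arXiv:2611.19372 (2026).

\bibitem{BK} J.~Bertrand and B.~Kloeckner, A geometric study of Wasserstein spaces: isometric rigidity in negative curvature, \emph{Int. Math. Res. Not.} (2016).

\bibitem{CDT} M.~C\'uth, M.~Doucha and T.~Titkos, Isometries of Lipschitz-free Banach spaces, \emph{J. London Math. Soc.} 110 (2024).

\bibitem{deLeeuw} K.~de Leeuw, Banach spaces of Lipschitz functions, \emph{Studia Math.} 21 (1961).

\bibitem{GTV} G.~P.~Geh\'er, T.~Titkos and D.~Virosztek, Isometric study of Wasserstein spaces -- the real line, \emph{Trans. Amer. Math. Soc.} 373 (2020).

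\bibitem{Godefroy} G.~Godefroy, Existence and uniqueness of isometric preduals: a survey, in \emph{Banach Space Theory}, Contemp. Math. 85, Amer. Math. Soc., 1989.

\bibitem{GK} G.~Godefroy and N.~J.~Kalton, Lipschitz-free Banach spaces, \emph{Studia Math.} 159 (2003).

\bibitem{GT} G.~Godefroy and M.~Talagrand, Classes d'espaces de Banach \`a pr\'edual unique, \emph{C. R. Acad. Sci. Paris} 292 (1981).

\bibitem{GGM} A.~Gonz\'alez-Sanz, M.~Groppe and A.~Munk, Nonlinear inverse optimal transport: identifiability of the transport cost from its marginals and optimal values, arXiv preprint (2023), version of June 2024.

\bibitem{IKW} Y.~Ivakhno, V.~Kadets and D.~Werner, The Daugavet property for spaces of Lipschitz functions, \emph{Math. Scand.} 101 (2007).

\bibitem{Kalton} N.~J.~Kalton, Spaces of Lipschitz and H\"older functions and their applications, \emph{Collect. Math.} 55 (2004).

\bibitem{Lenze} D.~Lenze, Rigidity of Wasserstein spaces over Riemannian manifolds, arXiv:2606.21986 (2026).

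\bibitem{MW} E.~Mayer-Wolf, Isometries between Banach spaces of Lipschitz functions, \emph{Israel J. Math.} 38 (1981).

\bibitem{WeaverBook} N.~Weaver, \emph{Lipschitz Algebras}, 2nd ed., World Scientific, 2018.

\bibitem{WeaverPredual} N.~Weaver, On the unique predual problem for Lipschitz spaces, \emph{Math. Proc. Cambridge Philos. Soc.} 165 (2018).

\bibitem{Whitney32} H.~Whitney, Congruent graphs and the connectivity of graphs, \emph{Amer. J. Math.} 54 (1932).

\bibitem{Whitney33} H.~Whitney, 2-isomorphic graphs, \emph{Amer. J. Math.} 55 (1933).

\end{thebibliography}

\end{document}
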